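\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Fcal{{\mathcal F}}
\def\Gh{{\widehat{G}}}
\def\wt{\widetilde}
\def\jp#1{{\left\langle{#1}\right\rangle}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Repa}{Re}
\DeclareMathOperator{\Impa}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Sharp H\"ormander--Melin inequality]
{Sharp H\"ormander--Melin inequality on compact manifolds and Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 35S05; Secondary 22E30, 35P15, 35L15}
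\keywords{Pseudo-differential operators, H\"ormander--Melin inequality,
Fefferman--Phong inequality, compact Lie groups, magnetic Laplacian}

\begin{abstract}
We prove the H\"ormander--Melin inequality without assuming that the
symplectic form has constant rank on the characteristic manifold.
The optimal gain is $2$, $8/5$ or $3/2$ derivatives, according as the
largest dimension of the kernel of this form is at most one, two, or at
least three. In particular, H\"ormander's gain of two derivatives is false
in general. We also show that on a non-commutative compact connected Lie
group the positivity of the full symbol gives no gain beyond the sharp
G{\aa}rding inequality, so that the Fefferman--Phong inequality holds only
on tori. The results are applied to magnetic Laplacians and to the
hyperbolic Cauchy problem.
\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for pseudo-differential operators underlie most energy
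estimates in microlocal analysis. Let us say that an operator $A$ of order
$m$ has {\em gain} $\kappa$ if
\begin{equation}\label{EQ:gain}
\Repa (Au,u)_{L^2}\geq -C\|u\|^2_{H^{(m-\kappa)/2}}
\end{equation}
for all test functions $u$. On $\R^n$, an operator with a non-negative
symbol in $S^m_{1,0}$ has gain $1$ by H\"ormander's sharp G{\aa}rding
inequality \cite{H66}, and even gain $2$ by the inequality of Fefferman and
Phong \cite{FP}. On compact Lie groups, Ruzhansky and Turunen \cite{RT}
obtained gain $1$ from the positivity of the full matrix-valued symbol.
Subelliptic and vector-valued versions of their theorem are given in
\cite{CFR} and \cite{KR}, see also \cite{BFF}. None of these results on
groups goes beyond gain $1$.

For a classical operator on a manifold, any gain $\kappa>1$ forces the
condition of Melin \cite{Melin},
\begin{equation}\label{EQ:Melin}
p\geq 0,\qquad p^s+\Tr^+F\geq 0\quad\text{on }\Sigma=\{p=0\}.
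\end{equation}
Here $p$ and $p^s$ are the principal and subprincipal symbols, and $F$ is
the Hamilton map. This condition lets the symbol be negative to the extent
permitted by the uncertainty principle. H\"ormander \cite{H77}, see also
\cite[Section~22.3]{H85}, proved that \eqref{EQ:Melin} gives gain $2$ under
two geometric hypotheses. The first is transversal ellipticity: $\Sigma$ is
a manifold, on which $p$ vanishes exactly to second order. The second is
that the symplectic form has constant rank on $\Sigma$. This theorem is
known as the H\"ormander, or H\"ormander--Melin, inequality.

The rank hypothesis excludes basic examples. It fails for magnetic
Laplacians whose field changes rank. It also fails for the sub-Laplacian
built from the root spaces of any compact semisimple Lie group of rank at
least two. The difficulty is that H\"ormander constructs a sum of squares
from the eigenspaces of $F$, and these jump where the rank changes. Parenti
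and Parmeggiani \cite{PP} relaxed the rank hypothesis under additional
assumptions on $F$. Weaker forms of transversal ellipticity are studied in
\cite{MPP}, and higher multiplicities in \cite{LL}. Without geometric
hypotheses, H\"ormander \cite{H79} obtained gain $6/5$ from a condition of
Melin type imposed on the whole phase space, see also H\'erau \cite{Herau}.
As far as we know, it has remained undecided whether the rank hypothesis
can simply be dropped.

The purpose of this paper is to settle this question and to find the exact
inequality that holds for variable rank. By Theorem~\ref{THM:main}, for
every transversally elliptic operator, condition \eqref{EQ:Melin} is
equivalent to gain $3/2$. If the kernel of the symplectic form on $\Sigma$
has dimension at most two, it is equivalent to gain $8/5$. By
Theorem~\ref{THM:sharp} both exponents are optimal, already for second
order differential operators on tori. Gain $2$ can fail even when $p^s$
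uses only an arbitrarily small fraction of $\Tr^+F$. A version of the
inequality with no assumption on $\Sigma$ is given in
Theorem~\ref{THM:squares}.

On a compact Lie group one might hope to avoid the geometry altogether, by
improving the theorem of \cite{RT} to a Fefferman--Phong inequality for
matrix-valued symbols. Theorem~\ref{THM:groups} shows that, among connected
groups, this is possible only on tori. On all the others the exponent in
\cite{RT} cannot be improved at all.

Our proof does not follow the eigenspaces of $F$ through the change of
rank. We write $p^s+\Tr^+F$ as the maximum of a convex family of smooth
functions, each of which gives a lower bound for the operator. These bounds
can be glued together by any Lipschitz partition of unity in the phase
space. With a semiclassical parameter $h$, a partition at scale $r$ costs
$h^2r^{-2}$. The minimax theorem allows us to choose the bounds with an
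error $hr^2$, which leads to $h^{3/2}$. If the family is a segment, a
selection lemma for two functions reduces the error to $hr^3$, which leads
to $h^{8/5}$. The gluing step is a form of the IMS localisation formula.
To carry it out for Lipschitz partitions we use Gaussian averages, in the
manner of the Wick calculus of Lerner \cite{Lerner} and of Lerner and
Morimoto \cite{LM}.

Throughout, $M$ is a compact manifold of dimension $n$ without boundary.
We fix a smooth positive density on $M$ and use it to identify functions
with half-densities. We write $\Psi^m(M)$ for the H\"ormander class of type
$(1,0)$ and $\Psi^m_{\rm cl}(M)$ for its subclass of classical operators.
Also, $D=-i\partial$, $\T=\R/2\pi\Z$, and
$\{a,b\}=\partial_\xi a\cdot\partial_x b-\partial_x a\cdot\partial_\xi b$.

The results are stated in Section~\ref{SEC:results}, with applications in
Corollaries~\ref{COR:magnetic} and \ref{COR:wave}.
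Section~\ref{SEC:prelim} contains the symbolic calculus and the linear
algebra that we need. The lower bounds are proved in
Section~\ref{SEC:proof}. The counterexamples and the applications are
treated in Section~\ref{SEC:optimal}.

\section{Sharp H\"ormander--Melin inequality}\label{SEC:results}

Let $A\in\Psi^m_{\rm cl}(M)$. We denote by $p$ and $p^s$ the real parts of
its principal and subprincipal symbols. Thus, in local coordinates in which
the density is the Lebesgue measure, $p+p^s$ is the Weyl symbol of
$(A+A^*)/2$ modulo $S^{m-2}_{1,0}$.

Suppose that $p\geq0$, and let $\Sigma=\{p=0\}\subset T^*M\setminus0$. For
$\rho\in\Sigma$ let $Q_\rho$ be one half of the Hessian of $p$ at $\rho$.
The {\em Hamilton map} $F_\rho$ is defined by
$\omega(X,F_\rho Y)=Q_\rho(X,Y)$, where $\omega$ is the symplectic form.
Its non-zero eigenvalues are $\pm i\mu_j$ with $\mu_j>0$, and
$\Tr^+F_\rho=\sum_j\mu_j$. Melin's theorem (\cite{Melin},
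\cite[Section~22.3]{H85}) says that \eqref{EQ:Melin} holds if and only if
for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{EQ:Melin-ineq}
\Repa(Au,u)\geq-\varepsilon\|u\|^2_{H^{(m-1)/2}}
-C_\varepsilon\|u\|^2_{H^{(m-2)/2}},\qquad u\in C^\infty(M).
\end{equation}

We call $A$ {\em transversally elliptic} if $p\geq0$, the set $\Sigma$ is a
smooth submanifold, and $\ker Q_\rho=T_\rho\Sigma$ for all $\rho\in\Sigma$.
In this case we let $\nu(\rho)$ be the dimension of the kernel of the
restriction of $\omega$ to $T_\rho\Sigma$. The {\em nullity} of $A$ is
$\nu=\max_{\rho\in\Sigma}\nu(\rho)$, with $\nu=0$ if $\Sigma$ is empty. We
put
$$
\kappa(\nu)=
\begin{cases}
2 & \text{if }\nu\leq1,\\
8/5 & \text{if }\nu=2,\\
3/2 & \text{if }\nu\geq3.
\end{cases}
$$
Our main result is the following.

\begin{thm}\label{THM:main}
Let $A\in\Psi^m_{\rm cl}(M)$ be transversally elliptic, of nullity $\nu$.
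Then the following statements are equivalent:
\begin{enumerate}
\item[(A)] $p^s+\Tr^+F\geq0$ on $\Sigma$.
\item[(B)] There is $C<\infty$ such that
$$
\Repa(Au,u)_{L^2(M)}\geq-C\|u\|^2_{H^{(m-\kappa(\nu))/2}(M)}
\qquad\text{for all } u\in C^\infty(M).
$$
\item[(C)] $A$ has gain $\kappa$ for some $\kappa>1$.
\end{enumerate}
\end{thm}

The proof also gives gain $2$ when $\nu(\rho)$ is locally constant, which
is H\"ormander's theorem. By parity, this covers the case $\nu\leq1$. One
cannot expect more than gain $2$, because (A) does not involve the terms of
order $m-2$. The two new exponents cannot be increased either:

\begin{thm}\label{THM:sharp}
For every $\nu\geq2$ there is a formally self-adjoint, transversally
elliptic differential operator of second order on $\T^{\nu+2}$, of nullity
$\nu$, which satisfies $|p^s|\leq\Tr^+F$ on $\Sigma$ and has no gain larger
than $\kappa(\nu)$.

Moreover, for every $\theta>0$ there is a formally self-adjoint,
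transversally elliptic differential operator of second order on $\T^5$
which satisfies $|p^s|\leq\theta\Tr^+F$ on $\Sigma$ and does not have
gain $2$.
\end{thm}

For example, near $x=s=0$ the operator for $\nu=3$ is
$$
D_x^2+\bigl(D_{y_1}+(\tfrac13x^3-s^2x)D_t\bigr)^2
+\bigl(D_{y_2}+sx^2D_t\bigr)^2-(x^2+s^2)D_t.
$$
The value $\theta=0$ has to be excluded in Theorem~\ref{THM:sharp}, since
the Fefferman--Phong inequality then gives gain $2$.

Our method also applies when $\Sigma$ is singular, or when $p$ vanishes to
higher order. For a real skew-symmetric matrix $b$ we write
$|b|=(b^*b)^{1/2}$ and $\Tr^+b=\frac12\Tr|b|$.

\begin{thm}\label{THM:squares}
Let $A\in\Psi^m_{\rm cl}(M)$, and let $y=(y_1,\ldots,y_d)$ be real smooth
functions on $T^*M\setminus0$, homogeneous of degree $m/2$. Assume that for
some constant $C_0\geq0$ we have
$$
p\geq|y|^2\quad\text{and}\quad
p^s+\Tr^+\bigl(\{y_j,y_k\}\bigr)_{j,k=1}^d\geq-C_0|y|
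$$
on the unit cosphere bundle of some Riemannian metric. Then $A$ has gain
$3/2$.
\end{thm}

The operator displayed above shows that this exponent is optimal as well.

Let now $G$ be a compact Lie group, with Lie algebra $\mathfrak g$ and
unitary dual $\Gh$. As in \cite{RT}, the full symbol of an operator $A$ on
$G$ is the matrix $\sigma_A(x,\xi)=\xi(x)^*(A\xi)(x)$, where
$(x,[\xi])\in G\times\Gh$. We write $\sigma_A\geq0$ if all these matrices
are positive semi-definite. By \cite[Theorem~2.1]{RT}, every
$A\in\Psi^m(G)$ with $\sigma_A\geq0$ has gain $1$.

\begin{thm}\label{THM:groups}
Let $G$ be a compact connected Lie group. If $G$ is a torus, then every
$A\in\Psi^m(G)$ with $\sigma_A\geq0$ has gain $2$. Otherwise, there is a
differential operator $A$ of second order on $G$ with $\sigma_A\geq0$ which
has no gain larger than $1$.
\end{thm}

The statement about tori is a simple consequence of \cite{FP}, and we
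include it to complete the picture.

\begin{rem}
Let $G$ be semisimple, with Cartan subalgebra $\mathfrak t$, and let
$X_1,\ldots,X_d$ be an orthonormal basis of $\mathfrak t^\perp$ for an
invariant inner product. Let $A=-\sum_jX_j^2+B$, where
$B\in\Psi^1_{\rm cl}(G)$ has principal symbol $b$. Then $A$ is transversally
elliptic, with $\Sigma\cong G\times(\mathfrak t\setminus0)$. By
Lemma~\ref{LEM:normal} below, $\nu(x,\eta)$ is the number of roots that
vanish at $\eta$. Hence the rank is not constant if $\dim\mathfrak t\geq2$.
Theorem~\ref{THM:main} shows that $\Repa(Au,u)\geq-C\|u\|^2_{H^{1/4}}$ if
and only if $\Repa b(x,\eta)+\sum_{\alpha>0}|\alpha(\eta)|\geq0$ on
$\Sigma$.
\end{rem}

Our first application concerns magnetic Laplacians. Let $M$ be Riemannian,
and let $E\to M$ be a Hermitian line bundle with a unitary connection of
curvature $-iB$. In an orthonormal frame the $2$-form $B$ is a real
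skew-symmetric matrix, and we put $b_0=\min_M\Tr^+B$.

\begin{cor}\label{COR:magnetic}
The lowest eigenvalue $\lambda(k)$ of the operator $\nabla^*\nabla$ on
$E^{\otimes k}$ satisfies
$$
\lambda(k)\geq b_0k-Ck^{1/2},\qquad k\geq1.
$$
There is an example on $\T^6$, with $b_0>0$, in which
$\lambda(k)\leq b_0k-ck^{1/2}$ for some $c>0$ and all large $k$.
\end{cor}

In the semiclassical notation $h=1/k$, the lower bound reads
$hb_0-Ch^{3/2}$. The general estimate of Helffer and Mohamed \cite{HM}, see
also \cite{HK}, has the remainder $h^{5/4}$.

The second application concerns the wave operator $\partial_{x_0}^2+A$,
where $A=A^*$ is a transversally elliptic differential operator of second
order. The condition $|p^s|\leq\Tr^+F$ of Ivrii and Petkov \cite{IP} and
H\"ormander \cite{H77} is necessary for its Cauchy problem to be well posed
in $C^\infty$. In the case of constant rank it makes $A$ bounded from below
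in $L^2$. For variable rank it is not sufficient:

\begin{cor}\label{COR:wave}
There is an operator $A$ of this kind on $\T^5$, with $|p^s|\leq\Tr^+F$ on
$\Sigma$, such that the Cauchy problem for $\partial_{x_0}^2+A$ is not well
posed in $C^\infty([0,T]\times\T^5)$ for any $T>0$.
\end{cor}

\section{Preliminary constructions}\label{SEC:prelim}

This section contains the three tools used in the proof of
Theorem~\ref{THM:main}: the Weyl calculus at the critical scale, Gaussian
averages of Lipschitz functions, and a description of the positive trace.

\subsection{On symbols and operators}

Let $0<h\leq1$. For a function $a$ of $X=(x,\xi)\in\R^{2n}$ we write
$a^w=a^w(x,hD)$ for its semiclassical Weyl quantization. Symbols may be
scalar, or may take values in the bounded operators between the spaces $\C$
and $\ell^2$. In the latter case they are measured in the operator norm.

We write $a\in S$ if $|\partial^\alpha a|\leq C_\alpha$ for all $\alpha$,
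and $a\in S_{1/2}$ if $|\partial^\alpha a|\leq C_\alpha h^{-|\alpha|/2}$
for all $\alpha$. The constants must be independent of $h$ and of any other
parameters. The notation $a\in\lambda S_{1/2}$ means that
$\lambda^{-1}a\in S_{1/2}$. For operators, $O(\lambda)$ refers to the
operator norm in $L^2$. We use the following standard facts.

\begin{prop}\label{PROP:calculus}
Let $a,b\in S_{1/2}$. Then $a^w=O(1)$, $(a^w)^*=(a^*)^w$, and
$a^wb^w=(a\#b)^w$ with $a\#b\in S_{1/2}$. Moreover:
\begin{enumerate}
\item[(i)] If $\nabla a\in\lambda S_{1/2}$ and $\nabla b\in\mu S_{1/2}$,
then $a\#b-ab\in h\lambda\mu S_{1/2}$.
\item[(ii)] If $\nabla^2a\in\lambda S_{1/2}$ and
$\nabla^2b\in\mu S_{1/2}$, then
$$a\#b-ab-\frac{h}{2i}\{a,b\}\in h^2\lambda\mu S_{1/2}.$$
\end{enumerate}
\end{prop}

See \cite[Chapter~4]{Zworski} and \cite[Sections~18.4--18.6]{H85}; the
latter also covers operator-valued symbols. To obtain the remainders in the
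form stated, one applies Taylor's formula in $t$ to
$e^{ith\,\omega(D_X,D_Y)/2}a(X)b(Y)$. These Gauss transforms are
equicontinuous on $S_{1/2}(\R^{4n})$ for $0\leq t\leq1$.

\subsection{Gaussian averages}

For a bounded continuous function $a$ on $\R^{2n}$ we put
$$
\wt a=a*\gamma_h,\qquad\gamma_h(X)=(\pi h)^{-n}e^{-|X|^2/h}.
$$
The operator $\wt a^{\,w}$ is the anti-Wick quantization of $a$, see
\cite[Section~2.4]{Lerner}. Therefore, for real $a$ and a constant
$\varepsilon$,
\begin{equation}\label{EQ:Wick}
a\geq-\varepsilon\quad\Longrightarrow\quad\wt a^{\,w}\geq-\varepsilon .
\end{equation}
The next lemma is a variant of the product formulae of the Wick calculus
in \cite{Lerner,LM}.

\begin{lem}\label{LEM:Gauss}
Let $a$ and $b$ be uniformly bounded functions, with Lipschitz constants
$K$ and $K'$. Then
$$
\wt a\in S_{1/2},\qquad\nabla\wt a\in KS_{1/2},\qquad
\wt{ab}-\wt a\,\wt b\in hKK'S_{1/2}.
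$$
If $a\in S$, then $\wt a-a\in hS$.
\end{lem}

\begin{proof}
We have $\int|Y|^j|\partial^\alpha\gamma_h(Y)|\,dY\leq
C_{j\alpha}h^{(j-|\alpha|)/2}$. With $j=0$ this gives the first assertion.
With $j=1$ it gives the second, because
$$
\partial^\alpha\wt a(X)=\int\bigl(a(Y)-a(X)\bigr)\,
\partial^\alpha\gamma_h(X-Y)\,dY\qquad\text{for }|\alpha|\geq1.
$$
For the third we write $(\wt{ab}-\wt a\,\wt b)(X)$ as
$$
\frac12\iint\bigl(a(Y)-a(Z)\bigr)\bigl(b(Y)-b(Z)\bigr)\,
\gamma_h(X-Y)\,\gamma_h(X-Z)\,dY\,dZ.
$$
Derivatives in $X$ fall only on the Gaussians, and the product of the two
differences is bounded by $2KK'(|X-Y|^2+|X-Z|^2)$. The last assertion
follows from Taylor's formula, since $\gamma_h$ is even.
\end{proof}

\subsection{Properties of the positive trace}

For real skew-symmetric matrices $\Theta$ and $b$ we put
$\jp{\Theta,b}=\frac12\sum_{j,k}\Theta_{jk}b_{jk}$. An orthogonal reduction
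of $b$ to $2\times2$ blocks shows that
\begin{equation}\label{EQ:dual}
\Tr^+b=\max\bigl\{\jp{\Theta,b}:\ \Theta\text{ real skew-symmetric},\
\|\Theta\|_{op}\leq1\bigr\}.
\end{equation}
If $b$ is invertible, the maximum is attained at $\Theta=b|b|^{-1}$, and
this matrix satisfies $\Theta^2=-I$.

\begin{lem}\label{LEM:normal}
Let $A$ be transversally elliptic and let $\rho\in\Sigma$. Then there are
smooth coordinates $(y,z)\in\R^d\times\R^{2n-d}$ centred at $\rho$ in which
$p=|y|^2$. In any such coordinates the matrix
$\beta(z)=(\{y_j,y_k\})|_{y=0}$ satisfies
$$
\Tr^+F_{(0,z)}=\Tr^+\beta(z),\qquad\nu(0,z)=\dim\ker\beta(z).
$$
The coordinates can be chosen so that $\beta=\beta_1\oplus\beta_0$, where
$\beta_1(z)$ is invertible and $\beta_0(z)$ has size
$\nu(\rho)\times\nu(\rho)$.
\end{lem}

\begin{proof}
Coordinates with $p=|y|^2$ are given by the Morse lemma with parameters.
Let $\mathsf H_j$ be the Hamilton field of $y_j$. On $\Sigma$ we have
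$Q=\sum_jdy_j\otimes dy_j$, so that $FY=\sum_jdy_j(Y)\,\mathsf H_j$. Thus
the $\mathsf H_j$ form a basis of the range of $F$, and
$F\mathsf H_k=\sum_j\beta_{kj}\mathsf H_j$. This proves the first identity.
The $\mathsf H_j$ also form a basis of the symplectic orthogonal of
$T\Sigma$, and $\sum_jc_j\mathsf H_j$ is tangent to $\Sigma$ if and only if
$\beta c=0$. This proves the second.

For small $z$, consider the spectral projection of the real symmetric
matrix $-\beta(z)^2$ for its eigenvalues close to $0$. It is smooth in $z$,
has rank $\nu(\rho)$, and commutes with $\beta(z)$. Smooth orthonormal
frames of its kernel and range give an orthogonal matrix $O(z)$ such that
$O\beta O^{-1}$ has the required block form. Replacing $y$ by $O(z)y$
preserves $|y|^2$ and replaces $\beta$ by $O\beta O^{-1}$.
\end{proof}

\section{Proof of the sharp H\"ormander--Melin inequality}
\label{SEC:proof}

A dyadic decomposition will reduce the problem to operators of the form
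\begin{equation}\label{EQ:H}
H=\sum_{j=1}^dL_j^2+hv^w,\qquad L_j=l_j^w,
\end{equation}
where $l_1,\ldots,l_d,v\in C_0^\infty(\R^{2n})$ are real and independent of
$h$. We write $l=(l_1,\ldots,l_d)$ and $b=(\{l_j,l_k\})$.

Let $\Fcal$ be a set of real functions, independent of $h$, which is
bounded in $S$. We call $\Fcal$ a {\em family of minorants} for $H$ if
there is a constant $C$ such that
\begin{equation}\label{EQ:minorant}
H\geq hf^w-Ch^2\qquad\text{for all } f\in\Fcal\text{ and }0<h\leq1.
\end{equation}
Melin's condition will produce a family whose pointwise supremum is
non-negative. The main task is to deduce a lower bound for $H$ from this.

\subsection{Construction of minorants}

As in H\"ormander's proof, we take squares of complex linear combinations
of the $L_j$. Real and imaginary parts of matrices are taken entry by
entry.

\begin{lem}\label{LEM:minorants}
Let $\Gamma\in S$ be a complex $d\times d$ matrix with
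$\Repa(\Gamma^*\Gamma)=I$ on $\supp l$, and let
$\Theta=-\Impa(\Gamma^*\Gamma)$. Let $c\in S$ take values in $\R^d$. Then
$$
f=v+\jp{\Theta,b}+c\cdot l
$$
satisfies $H\geq hf^w-Ch^2$. The constant is uniform when $\Gamma$ and $c$
range over bounded subsets of $S$.
\end{lem}

\begin{proof}
By the Leibniz rule and the skew-symmetry of $b$,
$$
\frac1{2i}\sum_j\bigl\{\overline{(\Gamma l)_j},(\Gamma l)_j\bigr\}
=\frac1{2i}\sum_{j,k}(\Gamma^*\Gamma)_{jk}b_{jk}+c'\cdot l
=-\jp{\Theta,b}+c'\cdot l
$$
for some $c'\in S$. The left-hand side is real, so we may take $c'$ to be
real. Put $e=-(c+c')/2$ and $a=\Gamma(l+he)$. By
Proposition~\ref{PROP:calculus}(ii) we have, modulo $h^2S_{1/2}$,
$$
\sum_j\overline{a_j}\#a_j\equiv
|l|^2+2h\,e\cdot l-h\jp{\Theta,b}+h\,c'\cdot l=|l|^2+hv-hf,
$$
and also $l_j\#l_j\equiv l_j^2$. Hence
$H-hf^w=\sum_j(a_j^w)^*a_j^w+O(h^2)$.
\end{proof}

\subsection{Lipschitz partitions of unity}

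We now show that minorants can be glued together.

\begin{prop}\label{PROP:gluing}
Let $\Fcal$ be a family of minorants for $H$, and let
$f_1,f_2,\ldots\in\Fcal$. Let
$\chi=(\chi_1,\chi_2,\ldots):\R^{2n}\to\ell^2$ have real components and
Lipschitz constant at most $K$, where $K\geq1$. Assume that for some
$\varepsilon\geq0$ we have
$$
\sum_k\chi_k^2=1\quad\text{and}\quad\sum_k\chi_k^2f_k\geq-\varepsilon
\qquad\text{on }\R^{2n}.
$$
Then $H\geq-h\varepsilon-Ch^2K^2$, where $C$ depends only on $l$, $v$ and
$\Fcal$.
\end{prop}

\begin{proof}
Let $T=\wt\chi^{\,w}:L^2(\R^n)\to L^2(\R^n;\ell^2)$. Scalar operators act
on $L^2(\R^n;\ell^2)$ componentwise. By Lemma~\ref{LEM:Gauss},
$$
\wt\chi\in S_{1/2},\qquad\nabla\wt\chi\in KS_{1/2},\qquad
|\wt\chi|^2-1\in hK^2S_{1/2}.
$$

Let $g\in S$ take values in the bounded operators on $\ell^2$. We apply
Proposition~\ref{PROP:calculus}(i) twice, replace $g$ by $\wt g$, and then
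apply Lemma~\ref{LEM:Gauss} twice. Modulo $hK^2S_{1/2}$ this gives
$$
\wt\chi^*\#g\#\wt\chi\equiv\wt\chi^*g\,\wt\chi
\equiv\wt\chi^*\,\wt g\,\wt\chi\equiv\wt{\chi^*g\chi}.
$$
We use this with $g=I$, with $g=vI$, and with
$g=\mathbf f:={\rm diag}(f_1,f_2,\ldots)$. In view of \eqref{EQ:Wick}, we
obtain
\begin{equation}\label{EQ:TT}
\begin{gathered}
T^*T=I+O(hK^2),\qquad T^*v^wT=v^w+O(hK^2),\\
T^*\mathbf f^wT\geq-\varepsilon-ChK^2.
\end{gathered}
\end{equation}

Next, let $R_j=L_jT-TL_j$. We claim that
\begin{equation}\label{EQ:comm}
R_j=O(hK),\qquad T^*R_j=O(h^{3/2}K^2).
\end{equation}
Since $\nabla^2\wt\chi\in h^{-1/2}KS_{1/2}$,
Proposition~\ref{PROP:calculus}(ii) gives
$$
R_j=-ih\{l_j,\wt\chi\}^w+O(h^{3/2}K).
$$
The bracket lies in $KS_{1/2}$, which proves the first estimate. Its
gradient lies in $h^{-1/2}KS_{1/2}$. Hence, by
Proposition~\ref{PROP:calculus}(i), we have modulo $h^{1/2}K^2S_{1/2}$
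$$
\wt\chi^*\#\{l_j,\wt\chi\}\equiv\wt\chi^*\{l_j,\wt\chi\}
=\tfrac12\bigl\{l_j,|\wt\chi|^2-1\bigr\}\equiv0,
$$
where we used that $\wt\chi$ is real. This proves the second estimate in
\eqref{EQ:comm}.

Now let $\|u\|_{L^2}=1$. We may assume that $(Hu,u)\leq0$, and then
$\|L_ju\|^2\leq Ch$ by \eqref{EQ:H}. From \eqref{EQ:TT} and \eqref{EQ:comm}
we get
\begin{align*}
\|L_jTu\|^2&=\|TL_ju\|^2+2\Repa(L_ju,T^*R_ju)+\|R_ju\|^2\\
&\leq\|L_ju\|^2+Ch^2K^2.
\end{align*}
With the estimate for $T^*v^wT$, this yields
$(HTu,Tu)\leq(Hu,u)+Ch^2K^2$. On the other hand, we apply
\eqref{EQ:minorant} with $f=f_k$ to the $k$-th component of $Tu$ and sum
over $k$. By \eqref{EQ:TT},
$$
(HTu,Tu)\geq h(\mathbf f^wTu,Tu)-Ch^2\|Tu\|^2\geq-h\varepsilon-Ch^2K^2.
$$
The two inequalities together prove the proposition.
\end{proof}

\subsection{A convex family of minorants}

\begin{prop}\label{PROP:convex}
Let $\Fcal$ be a convex family of minorants for $H$ such that
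$\sup_{f\in\Fcal}f(X)\geq0$ for every $X\in\R^{2n}$. Then
$H\geq-Ch^{3/2}$.
\end{prop}

\begin{proof}
We first show that for every closed ball $\mathbb B$ of radius $r$ there is
$f\in\Fcal$ with $f\geq-Cr^2$ on $\mathbb B$. Let $\mathcal J$ be the
closure of the set of first order Taylor polynomials of elements of $\Fcal$
at the centre of $\mathbb B$. It is a compact convex set of affine
functions. By Taylor's formula and the minimax theorem,
$$
-Cr^2\leq\min_{X\in\mathbb B}\ \max_{a\in\mathcal J}\,a(X)
=\max_{a\in\mathcal J}\ \min_{X\in\mathbb B}\,a(X).
$$
Choose $f\in\Fcal$ whose Taylor polynomial differs on $\mathbb B$ by at
most $r^2$ from a maximising $a$. By Taylor's formula again, $f$ has the
required property.

Let $\phi\in C_0^\infty(\R^{2n})$ be real, with
$\sum_{k\in\Z^{2n}}\phi(X-k)^2=1$. For $0<r\leq1$ put
$\chi_k(X)=\phi(X/r-k)$, and choose $f_k\in\Fcal$ with $f_k\geq-Cr^2$ on
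$\supp\chi_k$. The supports have bounded overlap, so
Proposition~\ref{PROP:gluing} applies with $K=C/r$ and $\varepsilon=Cr^2$.
It remains to take $r=h^{1/4}$.
\end{proof}

\subsection{Two minorants}

If the maximum of two quadratic forms is non-negative, then so is one of
their convex combinations. This is Yuan's form \cite{Yuan} of the
$S$-lemma, and it suggests that two minorants should allow one more term of
the Taylor expansion. On a ball, however, constant weights do not suffice,
as the functions $X_1$ and $-X_1(1+X_2)$ show near the origin. We therefore
let the weights vary.

\begin{lem}\label{LEM:selection}
Let $f,g\in C^3(\R^{2n})$ be real, with $\max(f,g)\geq0$. Assume that their
third derivatives in every unit direction are bounded by $\Lambda>0$. Then
for every $r>0$ there is a function $\phi:\R^{2n}\to[0,\pi/2]$, with
Lipschitz constant at most $\pi/r$, such that
$$
f\cos^2\phi+g\sin^2\phi\geq-\Lambda r^3.
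$$
\end{lem}

\begin{proof}
Put $f_1=f+\Lambda r^3$ and $g_1=g+\Lambda r^3$, so that
$\max(f_1,g_1)\geq\Lambda r^3$. For each $X$, the angles $\phi\in[0,\pi/2]$
with $f_1(X)\cos^2\phi+g_1(X)\sin^2\phi\geq0$ form a non-empty interval
$[\phi_-(X),\phi_+(X)]$. It is enough to prove that
\begin{equation}\label{EQ:pairs}
\phi_-(X)-\phi_+(Y)\leq\pi|X-Y|/r\qquad\text{for all }X,Y.
\end{equation}
Indeed, the function $\phi(Y)=\sup_X(\phi_-(X)-\pi|X-Y|/r)$ then lies
between $\phi_-$ and $\phi_+$, and has Lipschitz constant at most $\pi/r$.

We have $\phi_-(X)=0$ if $f_1(X)\geq0$, and $\phi_+(Y)=\pi/2$ if
$g_1(Y)\geq0$. Also, \eqref{EQ:pairs} is trivial for $|X-Y|\geq r/2$. So we
may assume that
$$
f_1(X)<0<g_1(X),\qquad g_1(Y)<0<f_1(Y),\qquad0<\delta:=|X-Y|<r/2.
$$
In this case
$$
\tan^2\phi_-(X)=-f_1(X)/g_1(X),\qquad\tan^2\phi_+(Y)=-f_1(Y)/g_1(Y).
$$

We restrict $f_1$ and $g_1$ to the line $t\mapsto X+t(Y-X)/\delta$. Let
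$f_2$ and $g_2$ be the polynomials of degree at most two which interpolate
them at $t=0,\delta,r$. On $[-r,r]$ the interpolation error is at most
$\Lambda|t(t-\delta)(t-r)|/6\leq\Lambda r^3/2$. Hence
\begin{equation}\label{EQ:maxpos}
\max(f_2,g_2)>0\qquad\text{on }[-r,r].
\end{equation}
Both polynomials change sign between $0$ and $\delta$, so we can write
$$
f_2(t)=c_1(t-t_1)(1+\alpha t),\qquad g_2(t)=c_2(t_2-t)(1+\beta t).
$$
Here $c_1,c_2>0$, $t_1,t_2\in(0,\delta)$, and the factors $1+\alpha t$ and
$1+\beta t$ are positive on $[0,\delta]$. Taking $t=t_1$ in
\eqref{EQ:maxpos} gives $t_1<t_2$. Therefore
\begin{equation}\label{EQ:ratio}
\frac{\tan^2\phi_-(X)}{\tan^2\phi_+(Y)}
=\frac{t_1}{t_2}\cdot\frac{\delta-t_2}{\delta-t_1}\cdot
\frac{1+\beta\delta}{1+\alpha\delta}
\leq\frac{1+\beta\delta}{1+\alpha\delta}.
\end{equation}
If $\beta\leq\alpha$, then $\phi_-(X)\leq\phi_+(Y)$ and we are done.

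Let $\beta>\alpha$. If $\alpha<-1/r$, then at $t=-1/\alpha\in(\delta,r)$ we
have $f_2=0$ and $g_2<0$. If $\beta>1/r$, then at $t=-1/\beta\in(-r,0)$ we
have $g_2=0$ and $f_2<0$. Both cases contradict \eqref{EQ:maxpos}. Thus
$\alpha\geq-1/r$ and $\beta\leq1/r$, and the right-hand side of
\eqref{EQ:ratio} is at most $(r+\delta)/(r-\delta)$. The derivative of
$\log\tan^2\phi$ is $4/\sin2\phi\geq4$, so that
$$
\phi_-(X)-\phi_+(Y)\leq\frac14\log\frac{r+\delta}{r-\delta}
\leq\frac{\delta}{r}.
$$
This proves \eqref{EQ:pairs}.
\end{proof}

\begin{prop}\label{PROP:two}
Let $\{f,g\}$ be a family of minorants for $H$ with $\max(f,g)\geq0$. Then
$H\geq-Ch^{8/5}$.
\end{prop}

\begin{proof}
Take $\phi$ from Lemma~\ref{LEM:selection} with $r=h^{1/5}$. Apply
Proposition~\ref{PROP:gluing} with $\chi=(\cos\phi,\sin\phi,0,\ldots)$,
$K=\pi/r$ and $\varepsilon=\Lambda r^3$.
\end{proof}

\subsection{The microlocal estimate}

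We now work in a chart of $M$, so that $p$ and $p^s$ are smooth functions
on an open set $\Omega\subset\R^n\times(\R^n\setminus0)$.

\begin{prop}\label{PROP:local}
Assume either that $A$ is as in Theorem~\ref{THM:main}, satisfies {\rm (A)},
and $\kappa=\kappa(\nu)$, or that $A$ is as in Theorem~\ref{THM:squares}
and $\kappa=3/2$. Then every $\rho\in\Omega$ has a neighbourhood $U$ such
that, for every real $\psi\in C_0^\infty(U)$,
\begin{equation}\label{EQ:local}
\bigl(\psi^2(p+hp^s)\bigr)^w\geq-C_\psi h^\kappa,\qquad0<h\leq1.
\end{equation}
\end{prop}

\begin{proof}
Suppose that $p=|y|^2$ on $U$, with real smooth $y=(y_1,\ldots,y_d)$. We
put $l=\psi y$ and $v=\psi^2p^s$. Then the operator in \eqref{EQ:local}
equals $H+O(h^2)$. Let $\mathcal I$ be the set of functions $c\cdot l$ with
$c\in C_0^\infty(U;\R^d)$. We have
\begin{equation}\label{EQ:ideal}
b_{jk}-\psi^2\{y_j,y_k\}=\{y_j,\psi\}\,l_k+\{\psi,y_k\}\,l_j\in\mathcal I.
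\end{equation}

We begin with the setting of Theorem~\ref{THM:main}. If $\rho\notin\Sigma$,
we take $U$ disjoint from $\Sigma$, $d=1$ and $y=\sqrt p$. Then
$v\in\mathcal I$, and Lemma~\ref{LEM:minorants} with $\Gamma=1$ and $f=0$
gives $H\geq-Ch^2$.

Let $\rho\in\Sigma$. We use the coordinates $(y,z)$ of
Lemma~\ref{LEM:normal} on a product of balls $U$. Put
$\Theta_1=\beta_1|\beta_1|^{-1}$, which is smooth in $z$. Let $\Theta_0$ be
a {\em constant} real skew-symmetric matrix of the same size as $\beta_0$,
with $\|\Theta_0\|_{op}\leq1$. The matrix
$$
\Gamma=2^{-1/2}(I-i\Theta_1)\oplus(I-i\Theta_0)^{1/2}
$$
is smooth on $U$ and satisfies
$\Gamma^*\Gamma=I-i(\Theta_1\oplus\Theta_0)$. We multiply it by a fixed
function in $C_0^\infty(U)$ equal to $1$ near $\supp\psi$. By
\eqref{EQ:ideal} and Taylor's formula in $y$, the function
$v-\psi^2p^s(0,z)$ and the entries of $b-\psi^2\beta(z)$ lie in
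$\mathcal I$. Hence Lemma~\ref{LEM:minorants} shows that the functions
$$
f_{\Theta_0}=\psi^2\bigl(p^s(0,z)+\Tr^+\beta_1(z)
+\jp{\Theta_0,\beta_0(z)}\bigr)
$$
form a family of minorants for $H$. This family is convex. By
\eqref{EQ:dual}, Lemma~\ref{LEM:normal} and (A),
$$
\max_{\Theta_0}f_{\Theta_0}
=\psi^2\bigl(p^s(0,z)+\Tr^+F_{(0,z)}\bigr)\geq0.
$$

Proposition~\ref{PROP:convex} now gives $H\geq-Ch^{3/2}$. If $\nu(\rho)=2$,
the maximum is attained at one of the two matrices
$\Theta_0=\pm\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$,
and Proposition~\ref{PROP:two} gives $H\geq-Ch^{8/5}$. If $\nu(\rho)\leq1$,
or if the rank is constant on $\Sigma\cap U$, then $\beta_0=0$. The family
then consists of one non-negative function, and
Proposition~\ref{PROP:gluing} with a constant $\chi$ gives $H\geq-Ch^2$.
Since $\kappa(\nu(\rho))\geq\kappa(\nu)$, we obtain \eqref{EQ:local}.

In the setting of Theorem~\ref{THM:squares}, let $U$ be relatively compact
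in $\Omega$. The semiclassical form of the Fefferman--Phong inequality
\cite[Section~18.6]{H85} gives $(\psi^2(p-|y|^2))^w\geq-Ch^2$. So we may
assume that $p=|y|^2$. Let $\beta=(\{y_j,y_k\})$. By homogeneity, there is
$C_1$ such that $p^s+\Tr^+\beta+C_1|y|\geq0$ on $U$. Consider the functions
$$
\psi^2\bigl(p^s+\jp{\Theta,\beta}+c\cdot y\bigr),\qquad
\|\Theta\|_{op}\leq1,\quad|c|\leq C_1,
$$
with constant real skew-symmetric $\Theta$ and constant $c\in\R^d$. By
\eqref{EQ:ideal} and Lemma~\ref{LEM:minorants} with
$\Gamma=(I-i\Theta)^{1/2}$, they form a convex family of minorants. Their
maximum is non-negative by \eqref{EQ:dual}, so
Proposition~\ref{PROP:convex} applies.
\end{proof}

\subsection{Proof of Theorems~\ref{THM:main} and \ref{THM:squares}}

Clearly (B) implies (C). By interpolation, (C) implies
\eqref{EQ:Melin-ineq}, and hence (A) by Melin's theorem. It remains to
deduce gain $\kappa$ from Proposition~\ref{PROP:local}. Since
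$\kappa\leq2$, operators of order $m-2$ can be neglected.

Let $P=(A+A^*)/2$. Take a finite partition $\sum_i\zeta_i^2=1$ by real
smooth functions, each supported in a chart in which the density is the
Lebesgue measure. Then
$$
P-\sum_i\zeta_iP\zeta_i=\frac12\sum_i[\zeta_i,[\zeta_i,P]]
\in\Psi^{m-2}(M).
$$
So it suffices to treat one operator $\zeta P\zeta$, viewed on $\R^n$. Let
$\varphi\in C_0^\infty(\R^n\setminus0)$ be real, with
$\sum_{k\geq0}\varphi(2^{-k}\xi)^2=1$ for large $|\xi|$. Modulo
$S^{m-2}_{1,0}$, the Weyl symbol of $\zeta P\zeta$ is $\sum_{k\geq0}a_k$,
where
$$
a_k(x,\xi)=\zeta(x)^2\varphi(2^{-k}\xi)^2\,(p+p^s)(x,\xi).
$$
Let $A_k=a_k^w(x,D)$. With $h=2^{-k}$, homogeneity gives
$$
A_k=h^{-m}\bigl(\zeta^2\varphi^2(p+hp^s)\bigr)^w(x,hD).
$$
By compactness, $\zeta(x)^2\varphi(\xi)^2$ is a finite sum of functions
$\psi^2$ as in Proposition~\ref{PROP:local}. Hence
$A_k\geq-C2^{k(m-\kappa)}$, with $C$ independent of $k$.

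Let $\varphi_1\in C_0^\infty(\R^n\setminus0)$ be real and equal to $1$ near
$\supp\varphi$, and put $\Phi_k=\varphi_1(2^{-k}D)$. The symbols $2^ka_k$
are bounded in $S^{m+1}_{1,0}$, and those of $\Phi_k$ are bounded in
$S^0_{1,0}$. All terms in the asymptotic expansion of the symbol of
$A_k-\Phi_kA_k\Phi_k$ vanish. Therefore the symbols of
$2^k(A_k-\Phi_kA_k\Phi_k)$ are bounded in $S^{m-2}_{1,0}$. Summing over
$k$, we obtain for $u\in C_0^\infty(\R^n)$
$$
(\zeta P\zeta u,u)\geq-C\sum_{k\geq0}2^{k(m-\kappa)}\|\Phi_ku\|_{L^2}^2
-C\|u\|^2_{H^{(m-2)/2}}\geq-C'\|u\|^2_{H^{(m-\kappa)/2}}.
$$
This completes the proof of both theorems. \qed

\section{Optimality and applications}\label{SEC:optimal}

\subsection{Model operators}\label{SEC:models}

Let $\nu\geq2$ and $N\geq2$. Let $W:\R^2\to\R^{\nu-1}$ and $V:\R^2\to\R$ be
homogeneous polynomials in $(x,s)$, of degrees $N+1$ and $N$, such that
\begin{equation}\label{EQ:VW}
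|V|\leq\theta\,|\partial_xW|\qquad\text{on }\R^2.
\end{equation}
Fix a real smooth $2\pi$-periodic function $\iota$ with $\iota(x)=x$ for
$|x|\leq1$, and put
$$
\mathsf W(x,s)=W(\iota(x),\iota(s)),\qquad
\mathsf V(x,s)=\iota'(x)\,V(\iota(x),\iota(s)).
$$
Then $|\mathsf V|\leq\theta|\partial_x\mathsf W|$. On $\T^{\nu+2}$, with
variables $(x,s,y_1,\ldots,y_{\nu-1},t)$, we consider the formally
self-adjoint operator
\begin{equation}\label{EQ:model}
A=D_x^2+\sum_{j=1}^{\nu-1}(D_{y_j}+\mathsf W_jD_t)^2-\mathsf VD_t.
\end{equation}

If $\xi,\eta,\tau$ are dual to $x,y,t$, then
$p=\xi^2+|\eta+\tau\mathsf W|^2$ and $p^s=-\tau\mathsf V$. The $\nu$
functions $\xi$ and $\eta_j+\tau\mathsf W_j$ have independent
differentials, so $A$ is transversally elliptic. Their only non-zero
brackets are
$\{\xi,\eta_j+\tau\mathsf W_j\}=\tau\,\partial_x\mathsf W_j$, and these
vanish at $x=s=0$. By Lemma~\ref{LEM:normal}, $A$ has nullity $\nu$, and on
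$\Sigma$ we have
$$
\Tr^+F=|\tau|\,|\partial_x\mathsf W|,\qquad|p^s|\leq\theta\Tr^+F.
$$
For $\mu>0$ and a function $f$ on $\R$ we put
$$
\mathcal E_\mu(f)=\int_\R\Bigl(|f'|^2+
\bigl(\mu^2|W(x,1)|^2-\mu V(x,1)\bigr)|f|^2\Bigr)\,dx.
$$

\begin{lem}\label{LEM:models}
Assume that $\mathcal E_\mu(f)<0$ for some $\mu>0$ and some $f$ which is
either a Schwartz function or a compactly supported Lipschitz function.
Then the operator \eqref{EQ:model} has no gain larger than $2-2/(N+2)$.
\end{lem}

\begin{proof}
By approximation we may take $f\in C_0^\infty(\R)$. Multiplying $f$ by a
function of $s$ supported close to $s=1$, we find $g\in C_0^\infty(\R^2)$
with $\|g\|_{L^2}=1$ and
\begin{equation}\label{EQ:g}
\iint\Bigl(|\partial_xg|^2+\bigl(\mu^2|W|^2-\mu V\bigr)|g|^2\Bigr)
\,dx\,ds=-c<0.
\end{equation}
For a large integer $k$ define $r$ by $kr^{N+2}=\mu$, and put
$$
u_k=(2\pi)^{-\nu/2}\,r^{-1}g(x/r,s/r)\,e^{ikt}.
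$$
Then $\|u_k\|_{L^2}=1$ and $\|u_k\|_{H^1}\leq Ck$. On $\supp u_k$ we have
$\mathsf W=W$ and $\mathsf V=V$, so by homogeneity
\begin{equation}\label{EQ:negative}
(Au_k,u_k)=-cr^{-2}=-c\,(k/\mu)^{2/(N+2)}.
\end{equation}
For $0\leq\kappa\leq2$, interpolation gives
$\|u_k\|^2_{H^{(2-\kappa)/2}}\leq Ck^{2-\kappa}$. Hence gain $\kappa$
requires $2-\kappa\geq2/(N+2)$. A gain larger than $2$ would imply gain
$2$, so it is excluded too.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:sharp}}

Let first $\nu\geq3$. We take $N=2$ and
\begin{equation}\label{EQ:cubic}
W=\bigl(\tfrac13x^3-s^2x,\ sx^2,\ 0,\ldots,0\bigr),\qquad V=x^2+s^2.
\end{equation}
Then $|\partial_xW|^2=(x^2-s^2)^2+4s^2x^2=V^2$, so \eqref{EQ:VW} holds with
$\theta=1$. With $\Phi(x)=x^4/12+x^2/2$ we have
$$
|W(x,1)|^2-V(x,1)=\Phi'(x)^2-\Phi''(x)-\tfrac13x^4.
$$
The function $e^{-\Phi}$ is annihilated by $D_x^2+\Phi'^2-\Phi''$. Hence
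$$
\mathcal E_1(e^{-\Phi})=-\frac13\int_\R x^4e^{-2\Phi}\,dx<0,
$$
and by Lemma~\ref{LEM:models} there is no gain larger than $3/2$.

Let next $\nu=2$. We take $N=3$ and
$$
W=8x^4+4s^2x^2-s^4,\qquad V=32\,sx^2.
$$
Then $|\partial_xW|=8|x|(4x^2+s^2)\geq|V|$, and
$$
W(x,1)^2-V(x,1)=64x^8+64x^6-40x^2+1.
$$
Let $f=\max(1-x^2,0)$. For even $j$ we have
$$
\frac{\int x^jf^2\,dx}{\int f^2\,dx}=\frac{15}{(j+1)(j+3)(j+5)},
\qquad\text{and}\qquad\frac{\int f'^2\,dx}{\int f^2\,dx}=\frac52.
$$
Consequently,
$$
\frac{\mathcal E_1(f)}{\|f\|_{L^2}^2}
=\frac52+\frac{320}{429}+\frac{320}{231}-\frac{40}{7}+1
=-\frac{499}{6006}<0.
$$
By Lemma~\ref{LEM:models} there is no gain larger than $8/5$.

Finally, let $\theta>0$. We take $\nu=3$ and an even $N>40/\theta^2$.
Identifying $\R^2$ with $\C$, we put
$$
W=(s+ix)^{N+1},\qquad V=\theta(N+1)(x^2+s^2)^{N/2}=\theta\,|\partial_xW|.
$$
Let $f=\max(1-Nx^2,0)$. On its support we have
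$|W(x,1)|^2\leq(1+1/N)^{N+1}\leq4$ and $V(x,1)\geq\theta N$. For
$\mu=\theta N/8$ we get
$$
\frac{\mathcal E_\mu(f)}{\|f\|^2_{L^2}}\leq\frac{5N}2+4\mu^2-\theta N\mu
=\frac{5N}2-\frac{\theta^2N^2}{16}<0.
$$
By Lemma~\ref{LEM:models}, the operator does not have gain $2$. \qed

\subsection{Proof of Theorem~\ref{THM:groups}}

Suppose that $G$ is not a torus, and choose $X,Y\in\mathfrak g$ with
$[X,Y]\neq0$. For an invariant inner product, $[X,Y]$ is orthogonal to $X$
and $Y$. So these three vectors are linearly independent. Put
$Y_x=\Ad(x^{-1})Y$, and define real vector fields on $G$ by
\begin{gather*}
L_Xf(x)=\tfrac{d}{dt}f(x\exp tX)|_{t=0},\qquad
R_Yf(x)=\tfrac{d}{dt}f(\exp(tY)x)|_{t=0},\\
Zf(x)=\tfrac{d}{dt}f(x\exp t[X,Y_x])|_{t=0}.
\end{gather*}
We claim that
$$
A=-L_X^2-R_Y^2-iZ
$$
has the required properties.

Let $\xi$ be an irreducible unitary representation. The matrices
$a=d\xi(X)$ and $b=d\xi(Y_x)=\xi(x)^*d\xi(Y)\xi(x)$ are skew-Hermitian. The
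symbols of $L_X^2$, $R_Y^2$ and $Z$ are $a^2$, $b^2$ and $[a,b]$. Hence
$$
\sigma_A(x,\xi)=-a^2-b^2-i[a,b]=(a+ib)^*(a+ib)\geq0.
$$
On the other hand, the fields $L_X$ and $R_Y$ commute, and $L_X,R_Y,Z$ are
linearly independent at the neutral element. So near this point there is a
real smooth function $\varphi$ with $L_X\varphi=R_Y\varphi=0$ and
$Z\varphi\leq-1$. Let $\chi\neq0$ be a smooth function supported there, and
let $u_k=\chi e^{ik\varphi}$. Then
$Au_k=e^{ik\varphi}(A\chi+k\chi Z\varphi)$, so that
$$
\Repa(Au_k,u_k)\leq-k\|\chi\|^2_{L^2}+C.
$$
For $1<\kappa\leq2$ we have
$\|u_k\|^2_{H^{(2-\kappa)/2}}\leq Ck^{2-\kappa}$. Letting $k\to\infty$, we
see that $A$ does not have gain $\kappa$.

Now let $G=\T^n$ and $\sigma_A\geq0$. By \cite{RT-torus}, $\sigma_A$ is the
restriction to $\T^n\times\Z^n$ of a symbol $a\in S^m_{1,0}(\R^n)$ which is
periodic in $x$. We may replace $a$ by its real part. On each unit cube of
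the lattice, $a(x,\cdot)$ differs by $O(\jp{\xi}^{m-2})$ from the
multilinear interpolant of its values at the vertices, where
$\jp\xi=(1+|\xi|^2)^{1/2}$. This interpolant is non-negative, so
$a+C\jp{\xi}^{m-2}\geq0$. The Fefferman--Phong inequality gives
$$
\Repa(a(x,D)w,w)_{L^2(\R^n)}\geq-C\|w\|^2_{H^{(m-2)/2}(\R^n)}
$$
for all Schwartz functions $w$. We take
$w=\varepsilon^{n/2}\chi(\varepsilon x)u(x)$, where $u$ is a trigonometric
polynomial, $\widehat\chi\in C_0^\infty(\R^n)$ and $\|\chi\|_{L^2}=1$. Then
$a(x,D)w=\varepsilon^{n/2}\chi(\varepsilon x)Au+O(\varepsilon)$ in
$L^2(\R^n)$, and similarly for $\jp{D}^{(m-2)/2}w$. Letting
$\varepsilon\to0$, we obtain gain $2$ for $A$. \qed

\subsection{Proof of Corollary~\ref{COR:magnetic}}

Let $\partial_t$ generate the circle action on the unit circle bundle of
$E^*$. Sections of $E^{\otimes k}$ correspond to functions $u$ on this
bundle with $D_tu=ku$. The operator $\nabla^*\nabla$ corresponds to the
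horizontal Laplacian $\Delta_H$. Locally $\Delta_H=\sum_jX_j^*X_j$, where
the real vector fields $X_j$ are the horizontal lifts of an orthonormal
frame. So $\Delta_H$ is transversally elliptic and its subprincipal symbol
vanishes.

On $\Sigma$ the matrix of brackets is $\pm\tau B$, where $\tau$ is the
symbol of $D_t$. Thus $A=\Delta_H-b_0D_t$ satisfies
$$
p^s+\Tr^+F=-b_0\tau+|\tau|\Tr^+B\geq0.
$$
Let $u$ be a normalised eigenfunction for $\lambda(k)$. We may assume that
$\lambda(k)\leq b_0k$, and then $\|u\|_{H^1}\leq Ck$.
Theorem~\ref{THM:main} gives
$$
\lambda(k)-b_0k=(Au,u)\geq-C\|u\|^2_{H^{1/4}}\geq-C'k^{1/2}.
$$

For the example we take $\mathsf W$ and $\mathsf V$ from \eqref{EQ:cubic}
with $\nu=3$, and use variables $(x,s,y_1,y_2,z_1,z_2)$ on $\T^6$. Let
$E_0$ be a line bundle on the flat torus $\T^2_z$ with the constant field
$\beta\,dz_1\wedge dz_2$, where $\beta=1/(2\pi)$. Let $e_k$ be a section of
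$E_0^{\otimes k}$ in the lowest Landau level, so that
$\|\nabla e_k\|^2=k\beta\|e_k\|^2\neq0$. We pull $E_0$ back to $\T^6$ and
add $-i\alpha$ to the connection, where
$\alpha=\mathsf W_1\,dy_1+\mathsf W_2\,dy_2$. With constants
$b>\max\mathsf V$ and $R>0$, we give $\T^6$ the metric
$$
dx^2+R^2ds^2+|dy|^2+\beta\,(b-\mathsf V)^{-1}|dz|^2.
$$

The field $B=d\alpha+\beta\,dz_1\wedge dz_2$ is block diagonal. By
\eqref{EQ:dual}, $\Tr^+d\alpha\geq|\partial_x\mathsf W|\geq\mathsf V$.
Therefore $\Tr^+B=\Tr^+d\alpha+b-\mathsf V\geq b$, with equality at
$x=s=0$. So $b_0=b>0$. Let $\varrho(x,s)$ be the volume density, let
$r=k^{-1/4}$, and take $g$ from \eqref{EQ:g} with $\mu=1$. The Rayleigh
quotient of the section $\varrho^{-1/2}g(x/r,s/r)\,e_k$ is
$$
b_0k+\bigl(-c+R^{-2}\|\partial_sg\|_{L^2}^2\bigr)k^{1/2}+O(k^{1/4}).
$$
The coefficient of $k^{1/2}$ is negative if $R$ is fixed large enough. \qed

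\subsection{Proof of Corollary~\ref{COR:wave}}

Let $A$ be given by \eqref{EQ:model} and \eqref{EQ:cubic} with $\nu=3$. On
functions of the form $w(x,s)e^{ikt}$ it acts as the self-adjoint operator
$$
A_k=D_x^2+k^2|\mathsf W|^2-k\mathsf V\geq-Ck.
$$
Take $u_k$ from the proof of Lemma~\ref{LEM:models}. By
\eqref{EQ:negative}, the spectral measure of $u_k$ has mean $-ck^{1/2}$.
Since it is supported in $[-Ck,\infty)$, it gives mass at least
$c_1k^{-1/2}$ to $(-\infty,-ck^{1/2}/2]$, for some $c_1>0$.

The function $U_k(x_0)=\cos(x_0\sqrt{A_k})\,u_k$ solves
$(\partial_{x_0}^2+A)U_k=0$ with the data $(u_k,0)$. It is smooth, because
this is a wave equation in $(x_0,x)$ whose potential and data depend
smoothly on the parameter $s$. By the spectral theorem, there is $c_2>0$
such that
$$
\|U_k(T)\|_{L^2}\geq(U_k(T),u_k)\geq c_1k^{-1/2}\cosh(c_2Tk^{1/4})-1.
$$
Suppose that all smooth data had a unique smooth solution. By the open
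mapping theorem, $\|U_k(T)\|_{L^2}$ would then be bounded by a constant
times a fixed $C^j$-norm of $u_k$. These norms grow only polynomially in
$k$, which is a contradiction. \qed

\end{document}
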